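# Low-Influence Directions and Dimension-Free Stability in Gaussian Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study convex sets under the standard Gaussian measure in arbitrary dimension. De, Nadimpalli and Servedio conjectured that a symmetric convex set is close to a cylinder along any direction of small convex influence, with an error that does not depend on the dimension. We prove the conjecture with a polynomial rate, and for subspaces of any dimension in place of a single direction. The result follows from a dimension-free stability theorem for the Gaussian Prékopa–Leindler inequality in total variation, in which only one of the two functions has to be log-concave. The main tool is an inequality for Brownian motion: an adapted drift of small energy rarely moves the endpoint out of a convex set, however large the surface area of the set is. We also obtain a dimension-free stable form of Anderson's inequality.

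*MSC classification*: 60E15, 52A40, 60H30

*Keywords*: convex influence, Prékopa–Leindler inequality, Ehrhard inequality, Anderson's inequality, stability, Föllmer drift

## 1 Introduction

Convex sets in Gaussian space describe many objects in statistics and learning theory. Examples are the acceptance regions of max-type and chi-square tests, simultaneous confidence regions, and intersections of halfspaces. The ambient dimension is often very large, so one looks for structural statements whose constants do not involve it.

A first question is how to recognize the directions that do not matter for such a set. De, Nadimpalli and Servedio (2022) measure the *convex influence* of a unit vector $v$ on a symmetric convex set $K$ through the reduction of the variance in direction $v$ caused by restricting the Gaussian measure to $K$. It vanishes exactly when $K$ is, up to a null set, a cylinder along $v$. They conjecture that this is robust: influence at most $\varepsilon$ should force $K$ to be within $\tau(\varepsilon)$ of such a cylinder, where $\tau(\varepsilon)\to0$ independently of the dimension. The analogue for monotone Boolean functions is immediate. The Gaussian statement is harder, because the influence only records the measures of the sections of $K$, whereas the conclusion concerns their positions.

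This leads to a second question, which the same authors identify as the obstacle. If two convex sets of equal Gaussian measure have a Minkowski average of nearly the same measure, must they nearly coincide? This asks for a dimension-free stable form of the Prékopa–Leindler inequality or, equivalently for equal measures, of the Ehrhard–Borell inequality.

We answer both questions, in three steps.

1. We show that the probability that an adapted drift moves the endpoint of a Brownian motion out of a convex set is at most linear in the norm of the drift. The constant depends only on the measure of the set.
2. We deduce that a Prékopa–Leindler deficit $D$ forces total variation distance at most $C D^{1/3}$, with $C$ independent of the dimension.
3. We prove the conjecture with $\tau(\varepsilon)=411\,\varepsilon^{1/13}$. The rate improves to $\varepsilon^{1/3}$ for sets whose measure is bounded below, and to $\{\varepsilon\log(en)\}^{1/3}$ for all sets in dimension $n$.

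The last rate is optimal up to the logarithm. We do not determine the best dimension-free exponent, which lies between $1/13$ and $1/3$.

There is a large literature on the stability of the Brunn–Minkowski and Prékopa–Leindler inequalities. Figalli, Maggi and Pratelli (2009) treat convex bodies, and Ball and Böröczky (2010) and Böröczky and De (2021) treat log-concave functions. Figalli, van Hintum and Tiba (2025) obtain the sharp exponent for general functions. In dimension $n$, the constants of these estimates depend on $n$. Eldan and Klartag (2014) study the role of the dimension for transportation distances. Dimension-free stability is known for the Gaussian isoperimetric inequality (Mossel and Neeman, 2015; Eldan, 2015; Barchiesi, Brancolini and Julin, 2017), whose extremal sets are halfspaces. In our problem every convex set belongs to an extremal pair; see Shenfeld and van Handel (2018) for the equality cases. The sparsification theorems of De, Nadimpalli, O'Donnell and Servedio (2024) and Nadimpalli (2026) approximate norms and narrow polytopes by low-dimensional ones, but they do not concern a prescribed direction.

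Our argument starts from the stochastic proof of the Prékopa–Leindler inequality by Borell (2000) and Lehec (2013), which is based on the drift of Föllmer (1985) and the formula of Boué and Dupuis (1998). The idea that a small deficit makes two Föllmer drifts close is used by Eldan and Mikulincer (2020) for the Shannon–Stam inequality. It gives two nearby random points, one in each set. The usual way to conclude from there is anti-concentration, as in Chernozhukov, Chetverikov and Kato (2015). This costs the Gaussian surface area, which can be of order $n^{1/4}$ (Ball, 1993; Nazarov, 2003). We avoid this cost by using the fact that the displacement between the two points is adapted. The proof involves a game between a controller and the drift. A different stochastic game is used by van Handel (2018) to prove Ehrhard's inequality.

We use the following notation. The standard Gaussian measure on the Euclidean space at hand is $\gamma$, and $\varphi,\Phi$ are the standard normal density and distribution function. For $f\ge0$ we put $\gamma(f)=\int f\,d\gamma$ and $d\nu_f=f\,d\gamma/\gamma(f)$. The heat semigroup is $P_tf(x)=\int f(x+\sqrt t\,z)\,d\gamma(z)$. We write $a_+=\max(a,0)$ and $d_{\rm TV}(\nu,\nu')=\sup_A|\nu(A)-\nu'(A)|$. Finally,
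$$\Lambda_n(\mu)=\min\big\{10\,\mu^{-5},\ 3\sqrt{\log(en)}\big\},\qquad 0<\mu\le1 .$$

Section 2 sets up the problem with a few examples. Section 3 introduces adapted shifts and the control procedure. The main theorems are stated in Section 4, and Section 5 examines their sharpness. All proofs are in the Appendix.

## 2 The Setting

Let $K=-K\subset\mathbb R^n$ be convex. Let $H$ be a linear subspace, with orthogonal projection $\Pi_H$. The influence of $H$ on $K$ is
$$I_H(K)=\int_K\big(\dim H-|\Pi_Hx|^2\big)\,d\gamma(x).$$
The convex influence of a unit vector $v$ is $\mathrm{Inf}_v[K]=I_{\mathbb Rv}(K)/\sqrt2$. We call $L$ an *$H$-cylinder* if $L+H=L$. The empty set is allowed.

**Conjecture** (De, Nadimpalli and Servedio, 2022, Conjecture 2). *There is a function $\tau$, independent of $n$, with $\tau(\varepsilon)\to0$ as $\varepsilon\to0$ and the following property. If $K$ is symmetric and convex and $\mathrm{Inf}_v[K]\le\varepsilon$, then $\gamma(K\triangle L)\le\tau(\varepsilon)$ for some symmetric convex $\mathbb Rv$-cylinder $L$.*

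We place this in a more general framework. Let $\lambda\in(0,1)$, and let $f,g,h\ge0$ satisfy
$$h\big((1-\lambda)x+\lambda y\big)\ge f(x)^{1-\lambda}g(y)^\lambda,\qquad x,y\in\mathbb R^n. \tag{2.1}$$
By the Prékopa–Leindler inequality, the *deficit*
$$D=\log\gamma(h)-(1-\lambda)\log\gamma(f)-\lambda\log\gamma(g) \tag{2.2}$$
is nonnegative. We ask whether a small $D$ forces $\nu_f$ and $\nu_g$ to be close. This covers the following cases.

**Example 1** (Minkowski averages). Let $f,g,h$ be the indicators of sets $A$, $A'$ and $C\supset(1-\lambda)A+\lambda A'$. Then
$$d_{\rm TV}(\nu_f,\nu_g)=1-\frac{\gamma(A\cap A')}{\max\{\gamma(A),\gamma(A')\}}. \tag{2.3}$$

**Example 2** (Sections). For $z\in H$ let $K_z=\{y\in H^\perp:y+z\in K\}$. Then $K_{-z}=-K_z$ and $(K_z+K_{-z})/2\subset K_0$. The deficit of this triple is $\log\{\gamma(K_0)/\gamma(K_z)\}$. We shall see that $I_H(K)$ controls its weighted average over $z$.

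**Example 3** (Mean shifts). For $a\in\mathbb R^n$, the average of $K+a$ and $K-a$ is $K$. Here $D\ge0$ is the inequality $\gamma(K+a)\le\gamma(K)$ of Anderson (1955). If $K$ is the acceptance region of a test, then $\gamma(K)-\gamma(K+a)$ is its power at $a$ minus its size.

## 3 Adapted Shifts

In this section we define two measures of sensitivity to a shift and describe the procedure that links them.

### 3.1 Exit probability and flux

A *basis* is a filtered probability space $(\Omega,(\mathcal F_t)_{t\le1},\mathrm P)$ satisfying the usual conditions, together with an $n$-dimensional $(\mathcal F_t)$-Brownian motion $W$ started at $0$. The filtration may be larger than the one generated by $W$. For a progressively measurable process $\delta$ put $\|\delta\|^2=\int_0^1|\delta_t|^2dt$. An *adapted shift of size $s$* is a random vector
$$u=\int_0^1\delta_t\,dt\qquad\text{with }\|\delta\|\le s\text{ everywhere on }\Omega .$$

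For $f:\mathbb R^n\to[0,1]$, define the *exit modulus*
$$\omega_f(s)=\sup\mathrm E\{f(W_1)-f(W_1+u)\}_+ ,$$
where the supremum is over all bases and all adapted shifts of size $s$. For $f=\mathbf 1_K$ this is the largest probability of being moved out of $K$.

If $f=e^{-F}$ with $F$ smooth and Lipschitz, define the *flux*
$$\kappa_f=\sup\mathrm E\big[f(W_1)\,\langle\nabla F(W_1),u\rangle_+\big],$$
where the supremum is over all bases and all adapted shifts of size $1$.

A bound on the flux can be integrated to a bound on the exit modulus. The main point is a converse for convex $F$: a crude bound on $\omega_f(s)$ at a single value of $s$ controls $\kappa_f$.

### 3.2 A two-point control procedure

Fix $s>0$, an integer $N$, and a finite set $\mathcal D\subset\mathbb R^n$ containing $0$. Suppose that the drift $\delta$ equals an $\mathcal F_{i/N}$-measurable vector $d_i\in\mathcal D$ on $[i/N,(i+1)/N)$, and that $\|\delta\|\le s$. Its accumulated shift and energy are
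$$y_i=N^{-1}\sum_{j<i}d_j,\qquad e_i=N^{-1}\sum_{j<i}|d_j|^2 .$$
Given an $(\mathcal F_t)$-Brownian motion $B$, we steer a process $X$ so that $f$ is large at both $X_1$ and $X_1+y_N$.

**S1** Put $G_N(x,y,e)=\min\{f(x),f(x+y)\}$.

**S2** For $i=N-1,\dots,0$ and $0\le e\le s^2$, put
$$G_i(x,y,e)=\min_{d\in\mathcal D:\ e+|d|^2/N\le s^2}P_{1/N}\big[G_{i+1}(\cdot,\,y+d/N,\,e+|d|^2/N)\big](x). \tag{3.1}$$

**S3** Start from $X_0=0$. On $[i/N,(i+1)/N)$ solve
$$dX_t=dB_t+b'_t\,dt,\qquad b'_t=\nabla\log P_{(i+1)/N-t}\big[G_{i+1}(\cdot,y_{i+1},e_{i+1})\big](X_t). \tag{3.2}$$

**Comment 3.1.** The pair $(y_{i+1},e_{i+1})$ is known at time $i/N$, so $b'$ is adapted. The minimum in S2 guards against every future choice of the drift. Hence the procedure needs no information on how $\delta$ depends on $B$.

## 4 Main Theorems

We work under the following conditions.

- **(A1)** $f:\mathbb R^n\to[0,1]$ is upper semicontinuous and log-concave, and $\gamma(f)>0$.
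- **(A1′)** $f=e^{-F}$, where $F\ge0$ is convex, smooth and Lipschitz.
- **(A2)** $g,h:\mathbb R^n\to[0,1]$ are upper semicontinuous, $\gamma(g)>0$, and (2.1) holds.

Condition (A1′) is used only as a regularization, and the Lipschitz constant enters none of the bounds. No convexity is imposed on $g$ or $h$.

### 4.1 Inequalities for adapted shifts

**Lemma 4.1** (From the exit modulus to the flux). *Under (A1′), if $s>0$ and $\omega_f(s)<\gamma(f)$, then*
$$\kappa_f\le\frac{\gamma(f)}{s}\,\log\frac{\gamma(f)}{\gamma(f)-\omega_f(s)} .$$

**Lemma 4.2** (From the flux to the exit modulus). *Under (A1′), $\omega_f(s)\le(\kappa_f+1)s$ for all $s>0$.*

When $\gamma(f)\ge2/3$, Girsanov's theorem alone gives the crude bound required by Lemma 4.1. Smaller masses are reached by applying the two lemmas alternately along the family $f^\theta$, $0\le\theta\le1$.

**Theorem 4.1** (Adapted shift inequality). *Under (A1), every adapted shift $u$ of size $s$ satisfies*
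$$\mathrm E\{f(W_1)-f(W_1+u)\}_+\le\big\{\Lambda_n(\gamma(f))-\tfrac12\big\}\,s .$$
*In particular, $\mathrm P(W_1\in K,\ W_1+u\notin K)\le10\,\gamma(K)^{-5}s$ for every closed convex set $K$ with $\gamma(K)>0$.*

### 4.2 Stability of the Prékopa–Leindler inequality

**Theorem 4.2** (Dimension-free stability). *Under (A1) and (A2), with $\mu=\gamma(f)$ and $D$ as in (2.2),*
$$d_{\rm TV}(\nu_f,\nu_g)\le2.4\,\Big\{\frac{\Lambda_n(\mu)}{\mu}\Big\}^{2/3}\Big\{\frac{D}{\lambda(1-\lambda)}\Big\}^{1/3}\le\frac{12}{\mu^{4}}\Big\{\frac{D}{\lambda(1-\lambda)}\Big\}^{1/3}.$$

Examples 1 and 3 lead to the following corollaries.

**Corollary 4.1** (Minkowski averages). *Let $A$ be closed and convex. Let $A'$ and $C\supset(1-\lambda)A+\lambda A'$ be Borel sets, with $\gamma(A),\gamma(A')>0$. If $\gamma(C)\le e^{D}\gamma(A)^{1-\lambda}\gamma(A')^\lambda$, then*
$$\gamma(A\triangle A')\le\frac{24}{\gamma(A)^4}\Big\{\frac{D}{\lambda(1-\lambda)}\Big\}^{1/3}.$$

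**Corollary 4.2** (Stable Anderson inequality). *For every symmetric convex $K\subset\mathbb R^n$ and every $a\in\mathbb R^n$,*
$$\gamma\big(K\triangle(K+a)\big)\le40\,\{\gamma(K)-\gamma(K+a)\}^{1/13}.$$

**Comment 4.1.** Consider a test with a symmetric convex acceptance region whose power at $a$ is close to its size. Corollary 4.2 says that, for most realizations of the noise, adding $a$ to the data does not change the decision.

**Comment 4.2** (Ehrhard's inequality). Suppose that $\gamma(A)=\gamma(A')=\mu$, and let $\eta=\Phi^{-1}(\gamma(C))-\Phi^{-1}(\mu)$ be the Ehrhard deficit. Then $\log\{\gamma(C)/\mu\}\le\eta/(\mu\sqrt{2\pi})$. Thus Corollary 4.1 is a dimension-free stable Ehrhard inequality for sets of equal measure, one of which is convex. Example 6 shows that no such statement holds for arbitrary pairs of measures.

### 4.3 Directions of low influence

**Theorem 4.3** (Subspaces of low influence). *Let $K\subset\mathbb R^n$ be closed, symmetric and convex. Let $H$ be any subspace and put $I=I_H(K)$.*

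*(i) If $\gamma(K)>0$, the cylinder $L=(K\cap H^\perp)+H$ satisfies*
$$\gamma(K\triangle L)\le400\,\gamma(K)^{-10/3}\,I^{1/3}.$$

*(ii) Whatever the measure of $K$, some symmetric convex $H$-cylinder $L$ satisfies*
$$\gamma(K\triangle L)\le\min\Big[400\,I^{1/13},\ 24\,\{I\log(en)\}^{1/3}\Big].$$

A convex set differs from its closure by a null set. Taking $H=\mathbb Rv$ therefore gives the following.

**Corollary 4.3** (The conjecture of De, Nadimpalli and Servedio). *The conjecture in Section 2 holds with $\tau(\varepsilon)=411\,\varepsilon^{1/13}$.*

## 5 Sharpness

The examples below show how far the rates and the hypotheses can be improved.

**Example 4** (Tilted slabs). Let $K=\{x:|x_1\cos\theta+x_2\sin\theta|\le w\}$, and let $H$ be the second coordinate axis. Then $I_H(K)=2w\varphi(w)\sin^2\theta$.

Take $\sin\theta=2w$ with $w$ small. Given the other coordinates, $K$ has conditional probability at most $2\Phi(1/2)-1<1/2$. Every $H$-cylinder is therefore at distance at least $\gamma(K)\ge2w\varphi(w)$ from $K$, while $I_H(K)=8w^3\varphi(w)$. Hence $\tau(\varepsilon)$ cannot be of smaller order than $\varepsilon^{1/3}$, and the second bound in Theorem 4.3(ii) is optimal up to the logarithm.

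With $w=1$ and $\theta\to0$, the influence is of order $\theta^2$ and the distance is of order $\theta$. So for sets of measure bounded below, the best exponent lies between $1/3$ and $1/2$.

**Example 5** (Anticipating shifts). Let $K=[-a_n,a_n]^n$ have measure $1/2$. Then $\max_j|W_{1,j}|-a_n\to0$ in probability. Moving the largest coordinate of $W_1$ outwards by a fixed $s>0$ causes an exit from $K$ with probability tending to $1/2$. So the dimension-free bound in Theorem 4.1 fails if one assumes only that $|u|\le s$.

**Example 6** (Unequal measures). The centered ball of radius $\sqrt n+a$ has measure tending to $\Phi(\sqrt2\,a)$. The Ehrhard deficit of the two balls with $a=0$ and $a=1$ thus tends to zero. These balls stay at positive distance from each other. They also stay at positive distance from all halfspaces, of which they are asymptotically independent. They therefore approach neither equality case of Ehrhard's inequality, namely equal convex sets or parallel halfspaces.

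# Appendix

## A Detailed Proofs

### A.1 Some useful lemmas

The first lemma is standard (Föllmer, 1985; Borell, 2000; Lehec, 2013). We include the proof of the form that we use.

**Lemma A.1** (Föllmer drift). *Let $\psi:\mathbb R^n\to(0,1]$ have an $\ell$-Lipschitz logarithm, and put $\beta(t,x)=\nabla\log P_{T-t}\psi(x)$ for $t<T$. Let $B$ be an $(\mathcal F_t)$-Brownian motion under $\mathrm P$.*

*(a) We have $|\beta|\le\ell$. For an integrable $\mathcal F_0$-measurable $X_0$, the equation $dX_t=dB_t+\beta(t,X_t)dt$ has a unique strong solution on $[0,T]$, and*
$$\mathrm E\Big[-\log\psi(X_T)+\tfrac12\int_0^T|\beta(t,X_t)|^2dt\ \Big|\ \mathcal F_0\Big]=-\log P_T\psi(X_0).$$

*(b) If $T=1$ and $X_0=0$, then $X$ is an $(\mathcal F_t)$-Brownian motion under $\{\gamma(\psi)/\psi(X_1)\}\cdot\mathrm P$. Under $\mathrm P$, $X_1$ has law $\nu_\psi$.*

*(c) For every bounded progressively measurable $b$,*
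$$-\log\gamma(\psi)\le\mathrm E\Big[-\log\psi\Big(B_1+\int_0^1b_t\,dt\Big)+\tfrac12\|b\|^2\Big].$$

**Proof.** The inequality $\psi(x+y)\le e^{\ell|y|}\psi(x)$ is preserved by $P_t$, so $|\beta|\le\ell$. The drift is smooth for $t<T$ and bounded. Hence a unique strong solution exists on $[0,T)$ and extends continuously to $T$.

The function $U(t,x)=\log P_{T-t}\psi(x)$ is continuous up to $T$ and solves $\partial_tU+\frac12\Delta U+\frac12|\nabla U|^2=0$. If $dX=dB+b\,dt$, Itô's formula gives
$$dU(t,X_t)=\langle\beta,dB_t\rangle+\tfrac12\big(|b_t|^2-|b_t-\beta|^2\big)dt .$$
Taking expectations proves (a) and (c). For $b=\beta$, the same formula gives $\gamma(\psi)/\psi(X_1)=\exp(-\int\langle\beta,dB\rangle-\frac12\int|\beta|^2dt)$, and (b) is Girsanov's theorem. ∎

**Lemma A.2** (Change of measure). *Let $u=\int_0^1\delta_tdt$ be an adapted shift of size $s$. For $r\in[0,1]$ put*
$$Z_r=\exp\Big(-r\int_0^1\langle\delta,dW\rangle-\tfrac{r^2}2\|\delta\|^2\Big),\qquad W^r_t=W_t+r\int_0^t\delta .$$
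*Then $W^r$ is an $(\mathcal F_t)$-Brownian motion under $\mathrm Q_r=Z_r\cdot\mathrm P$, and $\mathrm E(Z_1-1)_+\le s/2$. Consequently, $|\mathrm E\psi(W_1+u)-\gamma(\psi)|\le s/2$ for every Borel function $\psi$ with values in $[0,1]$.*

**Proof.** Novikov's condition holds, so Girsanov's theorem applies. The relative entropy of $\mathrm P$ with respect to $\mathrm Q_1$ is $\mathrm E\|\delta\|^2/2\le s^2/2$. Pinsker's inequality gives $\mathrm E(Z_1-1)_+=d_{\rm TV}(\mathrm P,\mathrm Q_1)\le s/2$. ∎

The next lemma is the Poincaré inequality for convex influences of De, Nadimpalli and Servedio (2022). It rests on the S-inequality of Latała and Oleszkiewicz (1999): if a closed symmetric convex set $M$ and a symmetric slab $S$ have the same Gaussian measure, then $\gamma(tM)\ge\gamma(tS)$ for $t\ge1$.

**Lemma A.3.** *A symmetric convex set $M\subset\mathbb R^d$ with $p=\gamma(M)$ satisfies $\int_M(d-|z|^2)\,d\gamma\ge p(1-p)$.*

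**Proof.** We may assume that $M$ is closed and $0<p<1$. Write $p=2\Phi(a)-1$. The integral is the derivative of $\gamma(tM)$ at $t=1$, so it is at least $2a\varphi(a)$ by the S-inequality. Now use $p\le2a\varphi(0)$ and $1-p\le e^{-a^2/2}$. ∎

### A.2 Proofs of Section 4.1

**Proof of Lemma 4.1.** Let $\ell$ be the Lipschitz constant of $F$ and put $\mu=\gamma(f)$. Fix a basis and an adapted shift $u$ of size $s$. By homogeneity of the flux, it suffices to prove
$$\mu^{-1}\,\mathrm E\big[f(W_1)\langle\nabla F(W_1),u\rangle_+\big]\le\log\mu-\log\{\mu-\omega_f(s)\}. \tag{A.1}$$

*Step 1: Discretization.* Put $d_0=0$. For $1\le i<N$, let $d_i$ be the vector $N\int_{(i-1)/N}^{i/N}\delta_tdt$ with each coordinate rounded towards zero to a multiple of $1/N$. Then $d_i$ is $\mathcal F_{i/N}$-measurable, and $N^{-1}\sum_i|d_i|^2\le s^2$ by Jensen's inequality. All $d_i$ lie in the finite set $\mathcal D=\{d\in N^{-1}\mathbb Z^n:|d|^2\le Ns^2\}$. Moreover,
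$$|y_N-u|\le s/\sqrt N+\sqrt n/N .$$
Since $\nabla F$ is bounded, it is enough to prove (A.1) for $u=y_N$. We are now in the setting of Section 3.2.

*Step 2: The value of the recursion.* Minima and the operators $P_t$ preserve the class of functions with values in $(0,1]$ and $\ell$-Lipschitz logarithm. So every $G_i(\cdot,y,e)$ belongs to this class.

Define a second drift recursively, with accumulated shift $y_i^*$ and energy $e_i^*$. Let $d_i^*$ be the first minimizer in (3.1) at the point $(W_{i/N},y_i^*,e_i^*)$, in a fixed ordering of $\mathcal D$. Then $y_N^*$ is an adapted shift of size $s$, and $G_i(W_{i/N},y_i^*,e_i^*)$ is a $\mathrm P$-martingale in $i$. Hence
$$G_0(0,0,0)=\mathrm E\min\{f(W_1),f(W_1+y_N^*)\}\ge\mu-\omega_f(s). \tag{A.2}$$

*Step 3: Tilting by $f$.* Let $\mathrm Q=\mu^{-1}f(W_1)\cdot\mathrm P$ and $b_t=\nabla\log P_{1-t}f(W_t)$. The density process of $\mathrm Q$ is $\mu^{-1}P_{1-t}f(W_t)$. By Girsanov's theorem, $B_t=W_t-\int_0^tb$ is an $(\mathcal F_t)$-Brownian motion under $\mathrm Q$. Lemma A.1(a) gives
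$$\mathrm E_{\mathrm Q}\big[F(W_1)+\tfrac12\|b\|^2\big]=-\log\mu . \tag{A.3}$$
By Bayes' formula,
$$b_t=\frac{\mathrm E[\nabla f(W_1)\mid\mathcal F_t]}{\mathrm E[f(W_1)\mid\mathcal F_t]}=-\mathrm E_{\mathrm Q}[\nabla F(W_1)\mid\mathcal F_t]. \tag{A.4}$$

*Step 4: The cost of the procedure.* Under $\mathrm Q$, run S3 with this Brownian motion $B$ and the drift $(d_i)$ of Step 1. The pair $(y_{i+1},e_{i+1})$ is $\mathcal F_{i/N}$-measurable and takes finitely many values. We may therefore apply Lemma A.1(a) separately on each of the corresponding events. This gives
$$\begin{aligned}
&\mathrm E_{\mathrm Q}\Big[-\log G_{i+1}(X_{(i+1)/N},y_{i+1},e_{i+1})+\tfrac12\int_{i/N}^{(i+1)/N}|b'_t|^2dt\ \Big|\ \mathcal F_{i/N}\Big]\\
&\qquad=-\log P_{1/N}\big[G_{i+1}(\cdot,y_{i+1},e_{i+1})\big](X_{i/N})\ \le\ -\log G_i(X_{i/N},y_i,e_i).
\end{aligned}$$
The inequality holds because $d_i$ is admissible in (3.1). Summing over $i$ and using (A.2), we get
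$$\mathrm E_{\mathrm Q}\big[\max\{F(X_1),F(X_1+u)\}+\tfrac12\|b'\|^2\big]\le-\log\{\mu-\omega_f(s)\}. \tag{A.5}$$
All terms are integrable, since the drifts are bounded and the logarithms are Lipschitz.

*Step 5: Convexity.* Apply the tangent inequality for $F$ at $W_1$ to both $X_1$ and $X_1+u$:
$$\max\{F(X_1),F(X_1+u)\}\ge F(W_1)+\langle\nabla F(W_1),X_1-W_1\rangle+\langle\nabla F(W_1),u\rangle_+ .$$
Similarly,
$$\tfrac12\|b'\|^2\ge\tfrac12\|b\|^2+\int_0^1\langle b_t,b'_t-b_t\rangle\,dt .$$
The processes $X$ and $W$ are driven by the same $B$, so $X_1-W_1=\int_0^1(b'_t-b_t)dt$. Since $b'-b$ is adapted, (A.4) yields
$$\mathrm E_{\mathrm Q}\int_0^1\langle b_t,b'_t-b_t\rangle\,dt=-\mathrm E_{\mathrm Q}\langle\nabla F(W_1),X_1-W_1\rangle .$$
The two linear terms thus cancel in expectation. By (A.3), the left side of (A.5) is at least
$$-\log\mu+\mathrm E_{\mathrm Q}\langle\nabla F(W_1),u\rangle_+ .$$
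This proves (A.1). ∎

**Proof of Lemma 4.2.** Let $u$ be an adapted shift of size $s$, and use the notation of Lemma A.2. Since $0\le f\le1$,
$$\{f(W_1)-f(W_1+u)\}_+\le\{Z_0f(W_1^0)-Z_1f(W_1^1)\}_++(Z_1-1)_+ .$$
Put $M_r=\int_0^1\langle\delta,dW\rangle+r\|\delta\|^2=\int_0^1\langle\delta,dW^r\rangle$. Then
$$-\frac{d}{dr}\big\{Z_rf(W_1^r)\big\}=Z_rf(W_1^r)\big\{M_r+\langle\nabla F(W_1^r),u\rangle\big\}.$$
Integrating over $r$ and taking expectations, we obtain
$$\mathrm E\{f(W_1)-f(W_1+u)\}_+\le\frac s2+\int_0^1\mathrm E_{\mathrm Q_r}\Big[(M_r)_++f(W_1^r)\langle\nabla F(W_1^r),u\rangle_+\Big]dr .$$
Under $\mathrm Q_r$ the variable $M_r$ is centered with variance at most $s^2$, so $\mathrm E_{\mathrm Q_r}(M_r)_+\le s/2$. The measure $\mathrm Q_r$ and the process $W^r$ form a basis on which $u$ is still an adapted shift of size $s$. So the last term has expectation at most $s\kappa_f$. ∎

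**Proof of Theorem 4.1.** Assume (A1′) first, and put $k_f=\kappa_f+3/2$. By Lemma 4.2 it suffices to show that $k_f\le\Lambda_n(\gamma(f))$.

*Step 1: The dimension-free bound.* We prove by induction on $j\ge0$ that
$$\gamma(f)\ge(2/3)^j\quad\Longrightarrow\quad k_f\le\tfrac32\,(6.4)^j. \tag{A.6}$$
For $j=0$ we have $f\equiv1$ and $\kappa_f=0$.

Let $j\ge1$ and $\mu=\gamma(f)\ge(2/3)^j$. By continuity there is $\theta\in[0,1]$ such that $\tilde f=f^\theta$ has $\gamma(\tilde f)=\min(1,3\mu/2)$. Then $\tilde f$ satisfies (A1′), $\tilde f\ge f$, and $\gamma(\tilde f)\ge(2/3)^{j-1}$. For all $x,x'$,
$$\{f(x)-f(x')\}_+\le\{\tilde f(x)-\tilde f(x')\}_++(\tilde f-f)(x').$$
Apply Lemma 4.2 to $\tilde f$ and Lemma A.2 to $\tilde f-f$. This gives
$$\omega_f(s)\le(\kappa_{\tilde f}+1)s+\frac\mu2+\frac s2=k_{\tilde f}\,s+\frac\mu2 .$$
Choose $s=0.3\,\mu/k_{\tilde f}$, so that $\omega_f(s)\le0.8\,\mu$. Lemma 4.1 now yields
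$$\kappa_f\le\frac{\log5}{0.3}\,k_{\tilde f}\le5.4\,k_{\tilde f}.$$
Since $k_{\tilde f}\ge3/2$, we get $k_f\le6.4\,k_{\tilde f}$. This proves (A.6).

Take $j=\lceil\log(1/\mu)/\log(3/2)\rceil$. As $6.4\le(3/2)^5$, we conclude that $k_f\le9.6\,\mu^{-5}$.

*Step 2: The bound uniform in $\gamma(f)$.* On each line, $f$ is unimodal with values in $[0,1]$, so its total variation there is at most $2$. Given $\mathcal F_t$, the vector $W_1$ is Gaussian with covariance $1-t$ times the identity. Integrating first along the direction of $\delta_t$ gives
$$\mathrm E\big[|\langle\nabla f(W_1),\delta_t\rangle|\ \big|\ \mathcal F_t\big]\le|\delta_t|\sqrt{\frac{2}{\pi(1-t)}} .$$
The same argument in each coordinate direction gives $\mathrm E|\nabla f(W_1)|\le n\sqrt{2/\pi}$.

Split a shift of size $1$ at time $1-n^{-2}$. The later part has length at most $1/n$, and the earlier part is handled by the Cauchy–Schwarz inequality in $t$. Thus
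$$\kappa_f\le\sqrt{2/\pi}\,\big(\sqrt{2\log n}+1\big)\le1.4\sqrt{\log(en)},$$
and so $k_f\le3\sqrt{\log(en)}$.

*Step 3: Removing the regularity.* Under (A1), $F=-\log f$ is proper, lower semicontinuous, convex and nonnegative. The functions $F_\ell(x)=\inf_y\{F(y)+\ell|x-y|\}$ are nonnegative, convex and $\ell$-Lipschitz, and they increase to $F$ everywhere. Convolve $F_\ell$ with a smooth probability density supported in the ball of radius $\ell^{-2}$. This changes it by at most $1/\ell$. We obtain functions satisfying (A1′) that converge to $f$ everywhere. Bounded convergence and the continuity of $\Lambda_n$ complete the proof. ∎

### A.3 Proofs of Section 4.2

**Proof of Theorem 4.2.**

*Step 1: Regularization.* Replace each $\psi\in\{f,g,h\}$ by $\psi_\ell(x)=\sup_y\psi(y)e^{-\ell|x-y|}$. These functions take values in $(0,1]$ and have $\ell$-Lipschitz logarithms. They satisfy (2.1) by the triangle inequality, and $f_\ell$ is log-concave. By upper semicontinuity, $\psi_\ell\downarrow\psi$ as $\ell\to\infty$, so both sides of the asserted inequality converge. We may thus assume that $\log f$, $\log g$ and $\log h$ are Lipschitz.

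*Step 2: The deficit bounds the energy.* On one basis with Brownian motion $B$, let
$$X_t=B_t+\int_0^tb,\qquad Y_t=B_t+\int_0^t\tilde b$$
be the processes of Lemma A.1 for $f$ and $g$. Put $\delta=\tilde b-b$. Lemma A.1(c), (2.1) and Lemma A.1(a) give
$$\begin{aligned}
-\log\gamma(h)&\le\mathrm E\Big[-\log h\big((1-\lambda)X_1+\lambda Y_1\big)+\tfrac12\|(1-\lambda)b+\lambda\tilde b\|^2\Big]\\
&\le-(1-\lambda)\log\gamma(f)-\lambda\log\gamma(g)-\tfrac12\lambda(1-\lambda)\,\mathrm E\|\delta\|^2 .
\end{aligned}$$
Hence $\mathrm E\|\delta\|^2\le\mathcal E$, where $\mathcal E=2D/\{\lambda(1-\lambda)\}$.

*Step 3: The energy bounds the distance.* Fix $s>0$. Switch off $\delta$ when $\int_0^t|\delta|^2$ reaches $s^2$, and let $u$ be the integral of the resulting drift. Then $Y_1=X_1+u$ outside an event of probability at most $\mathcal E/s^2$.

By Lemma A.1(b), $X$ is a Brownian motion under $\mathrm P'=\{\mu/f(X_1)\}\cdot\mathrm P$, and $u$ is an adapted shift of size $s$ on that basis. Write $\Lambda=\Lambda_n(\mu)$. For a Borel function $\psi$ with values in $[0,1]$, Theorem 4.1 and Lemma A.2 give
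$$\begin{aligned}
\mu\,\mathrm E\psi(X_1+u)&=\mathrm E'\big[f(X_1)\psi(X_1+u)\big]\\
&\le\mathrm E'\big[(f\psi)(X_1+u)\big]+\mathrm E'\{f(X_1)-f(X_1+u)\}_+\\
&\le\gamma(f\psi)+\frac s2+\Big(\Lambda-\frac12\Big)s .
\end{aligned}$$
Since $Y_1$ has law $\nu_g$, it follows that
$$d_{\rm TV}(\nu_f,\nu_g)\le\frac{\mathcal E}{s^2}+\frac{\Lambda s}{\mu}.$$
The infimum of the right side over $s>0$ is $3\cdot2^{-2/3}\,\mathcal E^{1/3}(\Lambda/\mu)^{2/3}$. Both bounds follow, because $3\cdot2^{-1/3}\le2.4$ and $2.4\cdot10^{2/3}\le12$. ∎

We record a special case for later use. Let $A,A',C$ be closed convex sets with $(A+A')/2\subset C$ and $\gamma(A)=\gamma(A')=m>0$. Then $A\cap A'\subset C$. By (2.3), Theorem 4.2 and $2.4\cdot4^{1/3}\le4$,
$$\gamma(A\setminus C)\le\gamma(A\setminus A')\le4\,\Lambda_n(m)^{2/3}\Big\{m\log\frac{\gamma(C)}m\Big\}^{1/3}. \tag{A.7}$$

**Proof of Corollary 4.1.** Suppose first that $A'$ is compact. Then $(1-\lambda)A+\lambda A'$ is closed and contained in $C$, so Theorem 4.2 applies to the three indicators. By (2.3), $\gamma(A\triangle A')$ is at most twice the total variation distance. For general $A'$, take compact subsets whose measures tend to $\gamma(A')$ and pass to the limit. ∎

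**Proof of Corollary 4.2.** We may assume that $K$ is closed. Put $m=\gamma(K+a)=\gamma(K-a)$ and $\eta=\gamma(K)-m\in[0,1]$. Then
$$\gamma\big(K\triangle(K+a)\big)=2\gamma\big((K+a)\setminus K\big)+\eta .$$
If $m\le\eta^{1/13}$, this is at most $3\eta^{1/13}$. Otherwise, apply (A.7) to $K+a$, $K-a$ and $K$, and use $m\log\{\gamma(K)/m\}\le\eta$. The distance is then at most
$$8\cdot10^{2/3}\,m^{-10/3}\eta^{1/3}+\eta\le40\,\eta^{1/13}. \qquad∎$$

### A.4 Proofs of Section 4.3

**Proof of Theorem 4.3.** If $\gamma(K)=0$, take $L=\emptyset$ in (ii). So assume $\mu=\gamma(K)>0$.

Let $Z$ be a standard Gaussian vector in $H$ and put $d=\dim H$. With the sections of Example 2, define $m(z)=\gamma(K_z)$ and $m_0=m(0)$. The function $m$ is even, and it is log-concave because marginals of log-concave functions are log-concave (Prékopa, 1973). Hence $m\le m_0$. We also have
$$\mu=\mathrm E\,m(Z),\qquad I=\mathrm E\big[m(Z)(d-|Z|^2)\big].$$
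In Steps 1–3, $L$ denotes the cylinder $K_0+H$, whose measure is $m_0$.

*Step 1: The influence bounds the average deficit.* For $0<t<1$, log-concavity gives
$$m(tz)\ge m(z)^t\,m_0^{1-t}\ge m(z)+(1-t)\,m(z)\log\frac{m_0}{m(z)},$$
where the last term is read as zero if $m(z)=0$. Differentiating the density of $tZ$ shows that $\{\mathrm E\,m(tZ)-\mathrm E\,m(Z)\}/(1-t)\to I$ as $t\uparrow1$. Therefore
$$\mathrm E\Big[m(Z)\log\frac{m_0}{m(Z)}\Big]\le I. \tag{A.8}$$

*Step 2: The measures of $K$ and $L$ are close.* Let $p(r)=\mathrm P\{m(Z)\ge r\}$. The sets $\{m\ge r\}$ are symmetric and convex. Integrating Lemma A.3 over $r$ gives $\int_0^{m_0}p(r)\{1-p(r)\}dr\le I$. Since $p$ is nonincreasing,
$$\operatorname{Var}m(Z)=\int_0^{m_0}\!\!\int_0^{m_0}p(r\vee r')\{1-p(r\wedge r')\}\,dr\,dr'\le m_0I .$$
By (A.8) and the inequality $1-x\le\log(1/x)$, we also have $\mathrm E[m(Z)\{m_0-m(Z)\}]\le m_0I$. Adding the two bounds gives
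$$\mu(m_0-\mu)\le2m_0I .$$
If $I\le\mu/4$, this implies first $m_0\le2\mu$ and then
$$m_0-\mu\le4I. \tag{A.9}$$

*Step 3: Most of $K$ lies in $L$.* We have $\gamma(K\setminus L)=\mathrm E\,\gamma(K_Z\setminus K_0)$. By (A.8), the event $\{m(Z)<m_0/2\}$ contributes at most $I/\log2$.

If $m(z)\ge m_0/2$, then $m(z)\ge\mu/2$. Apply (A.7) in $H^\perp$ to $K_z$, $K_{-z}$ and $K_0$. As $\Lambda_n(\cdot)$ is nonincreasing in its argument and nondecreasing in $n$,
$$\gamma(K_z\setminus K_0)\le4\,\Lambda_n(\mu/2)^{2/3}\Big\{m(z)\log\frac{m_0}{m(z)}\Big\}^{1/3}.$$
When $H^\perp=\{0\}$ the left side is zero. Jensen's inequality and (A.8) now give
$$\gamma(K\setminus L)\le4\,\Lambda_n(\mu/2)^{2/3}I^{1/3}+\frac{I}{\log2}.$$
Since $\gamma(K\triangle L)=2\gamma(K\setminus L)+m_0-\mu$, we obtain from (A.9)
$$\gamma(K\triangle L)\le8\,\Lambda_n(\mu/2)^{2/3}I^{1/3}+7I\qquad\text{if }I\le\mu/4. \tag{A.10}$$

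*Step 4: Conclusion.* We have $\Lambda_n(\mu/2)\le320\,\mu^{-5}$ and $8\cdot320^{2/3}+7\le400$. So (A.10) proves (i) when $I\le\mu/4$. When $I>\mu/4$, the bound in (i) exceeds one.

For the first bound in (ii), use (i) if $\mu\ge I^{1/13}$, and the empty cylinder otherwise.

For the second bound, suppose first that $I\le\mu/4$. Then it follows from (A.10), because $\Lambda_n\le3\sqrt{\log(en)}$ and $8\cdot3^{2/3}+7\le24$. If $I>\mu/4$, the empty cylinder is at distance $\mu\le\min(1,4I)\le(4I)^{1/3}$.

Whichever of $\emptyset$ and $K_0+H$ is closer to $K$ thus satisfies both bounds. ∎

**Proof of Corollary 4.3.** Apply Theorem 4.3(ii) to the closure of $K$, with $H=\mathbb Rv$ and $I\le\sqrt2\,\varepsilon$. It remains to note that $400\cdot2^{1/26}\le411$. ∎
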